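\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label=\roman*., ref=\roman*}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem*{claim}{Claim}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\id}{\mathrm{id}}

\title{A Tits alternative for surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finitely generated group of $C^2$ diffeomorphisms of a closed surface. We show that $G$ preserves a probability measure, contains a nonabelian free group, or preserves a measurable lamination made of stable manifolds of a random walk. Nothing is assumed about individual elements or about Lyapunov exponents. This proves Ghys's conjectural extension of Margulis's theorem for all such groups that preserve no measurable line field; the laminated case is left open. One ingredient concerns abstract groups: in the absence of nonabelian free subgroups, the increasing subsequences of a symmetric random walk have sublinear length, for every invariant partial order.
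\end{abstract}

\maketitle

\section{Context and contributions}

By a theorem of J. Tits \cite{tits}, a finitely generated linear group without nonabelian free subgroups is virtually solvable. Nothing so strong holds for groups of diffeomorphisms, but in dimension one the absence of free subgroups still has a dynamical consequence.

\begin{teo}[G. Margulis \cite{margulis}] \label{teo:margulis}
Every group of homeomorphisms of $S^1$ preserves a probability measure or contains a nonabelian free group.
\end{teo}

\'E. Ghys conjectured that the same holds for groups of diffeomorphisms of any compact manifold (see \cite{fisher}). By compactness of the space of probability measures, only finitely generated groups need to be considered. We study this conjecture on closed surfaces. The closest earlier result known to us assumes that the group already contains a hyperbolic element; see also \cite{henselLeRoux} for an alternative for homeomorphisms of the torus.

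\begin{teo}[S. Hurtado, J. Xue \cite{hurtadoXue}] \label{teo:HX}
Let $G \leq \Diff^1(\mathbb T^2)$ contain an Anosov diffeomorphism $f$. Then $G$ contains a nonabelian free group, or a subgroup of index at most two preserves the stable or the unstable foliation of $f$.
\end{teo}

We replace the Anosov element by a random walk. Throughout, $\mu$ is a symmetric probability measure on a group $G$ whose support $S$ is finite and generates $G$. Set $(\Omega,\P) = (S^\Z,\mu^{\otimes \Z})$, let $\sigma$ be the shift, and for $n \geq 0$ write
\[
	f^n_\omega = \omega_{n-1}\cdots\omega_0, \qquad f^{-n}_\omega = \omega_{-n}^{-1}\cdots\omega_{-1}^{-1}.
\]

Suppose that $G$ acts by $C^2$ diffeomorphisms on a closed surface, and that $\nu$ is an ergodic $\mu$-stationary measure with Lyapunov exponents $0$ and $\lambda<0$. For $\P\otimes\nu$-almost every $(\omega,x)$, a stable manifold $W(\omega,x)$ passes through $x$. Two curves through $x$ \emph{branch} if they cannot be parametrized by arc length from $x$ so as to agree wherever both are defined. We call $\nu$ \emph{laminated} if it has exponents $0$ and $\lambda<0$ and one of the following holds.
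\begin{enumerate}[label=(\alph*), ref=\alph*]
	\item \label{it:a} For almost every $x$, $\omega$ and $\omega'$, the curves $W(\omega,x)$ and $W(\omega',x)$ do not branch.
	\item \label{it:b} For almost every $(\omega,x)$ we have $\nu(W(\omega,x))>0$.
\end{enumerate}
In case \eqref{it:a} the stable manifolds through $x$ fit into one curve $L(x)$, and $gL(x) = L(gx)$ for $g \in G$. In case \eqref{it:b} the measure $\nu$ is carried by a $G$-invariant countable family of curves. Our main result is the following.

\begin{thmA} \label{teo:main}
Let $M$ be a closed surface, let $G \leq \Diff^2(M)$ be finitely generated, and let $K \subseteq M$ be nonempty, closed and $G$-invariant. For every $\mu$ as above, at least one of the following holds.
\begin{enumerate}
	\item \label{it:A1} $K$ carries a $G$-invariant probability measure.
	\item \label{it:A2} $G$ contains a nonabelian free group.
	\item \label{it:A3} $K$ carries a laminated $\mu$-stationary measure.
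\end{enumerate}
\end{thmA}

\begin{corA} \label{cor:ghys}
Let $M$, $G$, $K$ and $\mu$ be as in Theorem \ref{teo:main}. Assume that no ergodic $\mu$-stationary measure $\nu$ on $K$ admits a $G$-invariant $\nu$-measurable line field. Then $G$ preserves a probability measure on $K$ or contains a nonabelian free group.
\end{corA}

Theorem \ref{teo:main} falls short of the full conjecture: we do not know whether \eqref{it:A3} always implies \eqref{it:A1} or \eqref{it:A2}. Laminated measures do occur, for instance when a nonelementary Fuchsian group acts on the first factor of $S^1\times S^1$. What is missing is a version of Theorem \ref{teo:margulis} along the leaves of a measurable lamination. Stable directions that do not depend on $\omega$ are also the exceptional case in the classification of hyperbolic stationary measures by A. Brown and F. Rodriguez Hertz \cite{BRH1}. Condition \eqref{it:a} is more restrictive than theirs, as it concerns entire stable manifolds.

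Trajectories with nonzero exponents can be treated in every dimension, and without stationarity. Let $F(\omega,x) = (\sigma\omega,\omega_0 x)$. A probability measure on $\Omega\times M$ is \emph{$\P$-invariant} if it is $F$-invariant and projects to $\P$. Its exponents are those of the cocycle $D_xf^n_\omega$. The \emph{entropy of the walk} is $\lim_{r \to 0}\limsup_n \frac1n \E[\log N_\omega(n,r)]$, where $N_\omega(n,r)$ is the largest size of a set any two points of which are $r$-separated by some $f^t_\omega$ with $0 \leq t<n$.

\begin{thmA} \label{teo:hyp}
Let $M$ be a closed manifold and let $G \leq \Diff^2(M)$ be finitely generated. If some ergodic $\P$-invariant measure has no zero exponent, then $G$ contains a nonabelian free group. In particular this holds if $M$ is a surface and the walk has positive entropy.
\end{thmA}

We deduce Theorem \ref{teo:hyp} from a statement with no manifold in it.

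\begin{thmA} \label{teo:order}
Let $G$ be a finitely generated group with no nonabelian free subgroup, and let $\prec$ be a strict partial order on $G$ that is invariant under right multiplication. Let $\ell_n(\omega)$ be the length of the longest increasing subsequence of $f^0_\omega,\ldots,f^n_\omega$. Then $\E[\ell_n] = o(n)$.
\end{thmA}

The difficulty in Theorem \ref{teo:main} is the zero exponent, which rules out closing lemmas. We get around it in three steps. A ping-pong argument with Jacobians, modelled on the isometric circles of L. Ford \cite{ford}, shows that without free subgroups some trajectories contract area for a long time and then expand it. Plane topology turns such a trajectory into a group element that collapses one stable manifold and stretches along another. If stable manifolds branch, these elements play ping-pong on continua; this is a topological version of the argument behind Theorem \ref{teo:HX}. The use of independent random words as ping-pong players goes back to Y. Guivarc'h \cite{guivarch} and R. Aoun \cite{aoun}; for one-dimensional dynamics see \cite{malicetMiliton, gilabert}.

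\section{Preliminaries}

This section collects the results that we quote. General references are \cite{liuQian, kiferLiu}.

\subsection*{Notation}
We write $\Jac g(x) = |\det D_xg|$. A \emph{continuum} is a compact connected set. For a word $v = (s_0,\ldots,s_{n-1})$ in $S$, put $[v] = s_{n-1}\cdots s_0$ and $v^{-1} = (s_{n-1}^{-1},\ldots,s_0^{-1})$. Random words of length $n$ have law $\mu^{\otimes n}$, which is invariant under $v \mapsto v^{-1}$. The following observation will spare us from comparing a random word with itself.

\begin{lem} \label{lem:four}
Suppose that $G$ has no nonabelian free subgroup, and let $v_1,\ldots,v_4$ be words. There is a sequence $w_k \in \{v_{i_k}, v_{i_k}^{-1}\}$, $k \in \Z$, of some period $\ell$, such that $i_{k+1}\neq i_k$ for all $k$ and $[w_\ell]\cdots[w_1] = \id$.
\end{lem}

\begin{proof}
The elements $[v_2][v_1]$ and $[v_4][v_3]$ satisfy a nontrivial cyclically reduced relation. Write it out in terms of the $v_i$.
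\end{proof}

\subsection*{Random dynamical systems}
Let $G \leq \Diff^2(M)$ with $M$ closed. Since $\P$ is ergodic, the ergodic components of a $\P$-invariant measure are $\P$-invariant. Define $\check\omega_k = \omega_{-1-k}^{-1}$ and $\iota(\omega,x) = (\check\omega,x)$. Then $f^n_{\check\omega} = f^{-n}_\omega$ and $\iota F = F^{-1}\iota$. So $\iota$ acts on $\P$-invariant measures and changes the signs of their exponents.

A $\P$-invariant measure is \emph{Markov} if its conditional measures on the fibres $\{\omega\}\times M$ depend only on the past $(\omega_k)_{k<0}$. Markov measures correspond bijectively to stationary measures, and ergodic ones to ergodic ones. The measure $m_\nu$ associated with $\nu$ agrees with $\P\otimes\nu$ on sets that depend only on $x$ and on the future $(\omega_k)_{k \geq 0}$. If $m_\nu$ and $\iota_*m_\nu$ are both Markov, then the conditional measures are constant, and $\nu$ is $G$-invariant. The next result is known as the invariance principle.

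\begin{teo}[\cite{ledrappier, crauel}, {\cite[Theorem B]{avilaViana}}] \label{teo:invariance}
An ergodic $\P$-invariant measure with no positive exponent is Markov.
\end{teo}

We also need the graph transform step of A. Katok's closing lemma \cite{katok}, in the Lyapunov charts of a random system \cite{ledrappierYoung, liuQian}.

\begin{teo} \label{teo:katok}
Let $m$ be an ergodic $\P$-invariant measure with no zero exponent and with $u < d = \dim M$ positive exponents, counted with multiplicity. There are a set $A$ with $m(A)>0$, an integer $N$, and a product of closed balls $B^u\times B^{d-u}$ in a chart of $M$, such that the following holds whenever $n \geq N$ and both $(\omega,x)$ and $F^n(\omega,x)$ lie in $A$.
\begin{enumerate}
	\item If $u=0$, then $f^n_\omega$ maps $B^d$ into its interior.
	\item If $u>0$, then every admissible graph has a proper subset that $f^n_\omega$ maps onto an admissible graph. Here an \emph{admissible graph} is the graph of a $1$-Lipschitz map $B^u \to B^{d-u}$.
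\end{enumerate}
\end{teo}

One takes for $A$ a set on which the Lyapunov charts have size bounded below and are very close to one fixed chart. The balls are taken much smaller than these charts.

\subsection*{Stable manifolds}
Let $M$ be a surface. For any $\P$-invariant measure and almost every $p = (\omega,x)$ with exponents $0$ and $\lambda<0$, the set
\[
	W(p) = \Big\{y \in M \ \Big|\ \limsup_{n\to\infty}\tfrac1n \log d(f^n_\omega x, f^n_\omega y) \leq \lambda\Big\}
\]
is an injectively immersed $C^1$ line \cite{ruelle, liuQian}. It has an arc length parametrization $\gamma_p$ on an open interval, with $\gamma_p(0)=x$, which depends measurably on $p$. The images under $f^n_\omega$ of any compact arc of $W(p)$ have exponentially decaying length. The curve $W(p)$ depends only on $x$ and on the future, and $\omega_0W(p) = W(Fp)$. For fixed $\omega$ and $\lambda$, two such curves are equal or disjoint.

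\begin{teo}[{A. Brown, F. Rodriguez Hertz \cite[Section 2]{BRH2}}] \label{teo:BRH}
Let $\nu$ be an ergodic stationary measure with exponents $0$ and $\lambda<0$ that is not $G$-invariant. Then the conditional measures of $\P\otimes\nu$ along the curves $\{\omega\}\times W(\omega,x)$ have no atoms.
\end{teo}

Indeed, the Furstenberg entropy of $\nu$ is positive. By the entropy formula of \cite{BRH2}, it is at most $|\lambda|$ times the pointwise dimension of these conditional measures.

\subsection*{Plane topology}
We use three classical facts.
\begin{enumerate}[label=(P\arabic*), ref=P\arabic*]
	\item \label{P1} If a continuous real function on a continuum takes a value $\leq a$ and a value $\geq b$, where $a<b$, then it maps some subcontinuum onto $[a,b]$.
	\item \label{P2} If two closed sets cover a square, then the first contains a continuum joining the vertical sides or the second contains a continuum joining the horizontal sides.
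	\item \label{P3} Two continua in a closed disc meet if they join pairs of boundary points that separate each other.
\end{enumerate}

\section{Free subgroups from increasing subsequences}

\begin{proof}[\textbf{Proof of Theorem \ref{teo:order}}]
Suppose that $\limsup_n \E[\ell_n]/n>0$. Consider the pairs $(\omega,T)$ with $T \subseteq \Z$ such that $t \mapsto f^t_\omega$ is strictly increasing on $T$. They form a compact set, which is preserved by $(\omega,T)\mapsto(\sigma\omega,T-1)$ because the order is right-invariant.

Let $T_n(\omega) \subseteq [0,n]$ realize $\ell_n(\omega)$. Average the first $n+1$ shifts of the law of $(\omega,T_n(\omega))$, pass to a limit, and then to an ergodic component. This gives an ergodic invariant measure that projects to $\P$ and for which $0 \in T$ with positive probability. Let $\epsilon_R$ be the probability that $T$ misses $[1,R]$. Then $\epsilon_R \to 0$.

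Call $T \subseteq \N$ an \emph{$\omega$-chain} if $t \mapsto f^t_\omega$ is strictly increasing on $T$ and, for every $R$, the set of $n$ with $T\cap(n,n+R] = \emptyset$ has upper density at most $\epsilon_R$. By the ergodic theorem, $T \cap \N$ is an $\omega$-chain for almost every $(\omega,T)$. Choose $R_0$ with $\epsilon_{R_0}\leq 1/2$ and put $k = 2R_0$. Every $\omega$-chain has lower density at least $1/k$. Hence a family of $\omega$-chains with pairwise finite intersections has at most $k$ members.

Let $\eta = 1/200$ and fix $R$ with $(k+1)\epsilon_R<\eta$. Let $B_R \subseteq G$ be the ball of radius $R$ for the generating set $S$, and define
\[
	X(\omega) = \{a \in B_R \mid \text{for some $\omega$-chain $T$ we have } a \prec f^t_\omega \text{ for all } t \in T\}.
\]
This is a measurable function for the completion of $\P$, as it is defined by analytic conditions. If an $\omega$-chain contains some $t \in [1,R]$, then $f^t_\omega \in X(\omega)$. So $\P[X = \emptyset] \leq \epsilon_R$.

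\begin{claim}
For arbitrarily large $n$, with probability greater than $1-2\eta$ the set $X(\omega)$ is nonempty and
\begin{equation} \label{eq:step}
	\text{for every } a \in X(\omega) \text{ there is } b \in X(\sigma^n\omega) \text{ with } a \prec b f^n_\omega.
\end{equation}
\end{claim}

\begin{proof}[Proof of the claim]
Fix $\omega$ and a maximal family $T_1,\ldots,T_j$ of $\omega$-chains with pairwise finite intersections, so $j \leq k$. Let $a \in X(\omega)$. By maximality, a chain witnessing this meets some $T_i$. By transitivity, $a \prec f^t_\omega$ for all large $t \in T_i$.

Suppose that $n$ is large and that $T_i$ contains some $t \in (n,n+R]$. Put $b = f^t_\omega (f^n_\omega)^{-1} \in B_R$. Then $a \prec bf^n_\omega$, and the $\sigma^n\omega$-chain $(T_i\cap(t,\infty))-n$ shows that $b \in X(\sigma^n\omega)$.

As $X(\omega)$ is finite, \eqref{eq:step} therefore holds for all large $n$ such that every $T_i$ meets $(n,n+R]$. The remaining $n$ have upper density at most $k\epsilon_R$, whatever $\omega$ is. The claim follows from Fatou's lemma.
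\end{proof}

Choose a function $Y$ of finitely many letters $\omega_0,\ldots,\omega_r$ with $\P[X \neq Y]<\eta$, and then $n>r$ as in the claim. Call an ordered pair $(v,w)$ of words of length $n$ \emph{good} if $Y(v) \neq \emptyset$ and every $a \in Y(v)$ satisfies $a \prec b[v]$ for some $b \in Y(w)$. Two independent random words form a good pair with probability greater than $1-4\eta$. Since $48\cdot4\eta<1$, there are words $v_1,\ldots,v_4$ such that all $48$ pairs $(v_i^{\pm1},v_j^{\pm1})$ with $i \neq j$ are good.

Let $(w_t)$ be the sequence given by Lemma \ref{lem:four}, with period $\ell$. Inductively we find $a_t \in Y(w_t)$ with $a_t \prec a_{t+1}[w_t]$ for all $t \geq 1$. Since $[w_\ell]\cdots[w_1] = \id$, right-invariance gives
\[
	a_1 \prec a_{\ell+1} \prec a_{2\ell+1} \prec \cdots.
\]
This is impossible in the finite set $B_R$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{teo:hyp}}]
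Let $m$ be ergodic with no zero exponent. After replacing $m$ by $\iota_*m$ if necessary, Theorem \ref{teo:katok} applies. Let $\Sigma$ be the set of elements of $G$ that have the property stated there for $f^n_\omega$. It is a semigroup. It does not contain the identity; when $u>0$, this is because no admissible graph is a proper subset of another. So the rule $a \prec b \iff ba^{-1} \in \Sigma$ defines a right-invariant strict partial order.

For $m$-almost every $(\omega,x)$, the times $t$ with $F^t(\omega,x) \in A$ have density $m(A)$. Keeping every $N$th one gives an increasing subsequence of $(f^t_\omega)$ of density $m(A)/N$. By Theorem \ref{teo:order}, $G$ contains a nonabelian free group.

If the walk has positive entropy, the variational principle gives an ergodic $\P$-invariant measure with positive fibre entropy. By Ruelle's inequality for $F$ and $F^{-1}$, it has a positive and a negative exponent (see \cite{kiferLiu} for both results). On a surface it has no others.
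\end{proof}

\section{Free subgroups in $\Diff^2(M)$}

\subsection*{Preliminary statements}
From now on $M$ is a closed surface and $G \leq \Diff^2(M)$. An \emph{arc} is a $C^1$ embedding of a compact interval into $M$; we often identify it with its image.

A closed set \emph{$\theta$-follows} an arc $V$ if it contains a continuum that lies in the closed $\theta$-neighbourhood of $V$ and meets the closed $\theta$-balls around both endpoints of $V$. By \eqref{P1}, applied to the projection of a tubular neighbourhood, a set that follows $V$ closely also follows any given subarc of $V$ closely.

Two arcs $V,V'$ \emph{cross} if, for some $\theta>0$, every closed set that $\theta$-follows $V$ meets every closed set that $\theta$-follows $V'$. By \eqref{P1} and \eqref{P3}, this happens if they meet transversally at interior points. It also happens if they contain subarcs that are, in some chart, the graphs of two functions whose difference takes both signs. A \emph{triangle} is a triple of pairwise crossing arcs.

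We say that $V$ and $V'$ are \emph{linked} if for every $\theta>0$ there is $g \in G$ such that
\begin{equation} \label{eq:linked}
	\text{if $M = A\cup B$ with $A,B$ closed, then $A$ $\theta$-follows $V$ or $gB$ $\theta$-follows $V'$.}
\end{equation}
If $g$ satisfies \eqref{eq:linked} for $(V,V')$, then $g^{-1}$ satisfies it for $(V',V)$. The set of arcs linked to a given arc is closed under taking subarcs, $G$-translates and uniform limits.

\begin{lem} \label{lem:pingpong}
Let $(V_1,V_2,V_3)$ and $(V_1',V_2',V_3')$ be triangles such that $V_i$ and $V_i'$ are linked for each $i$. Then $G$ contains a nonabelian free group.
\end{lem}

\begin{proof}
Choose a very short arc $C_i$ crossing each $V_i$. Let $\theta$ be small enough to witness all the crossings involved, and so that no $C_i$ $\theta$-follows any $V_j$. Let $g_i$ satisfy \eqref{eq:linked} for $V_i$, $V_i'$ and $\theta$.

Suppose that a closed set $C$ meets every closed set that $\theta$-follows $V_i$. We claim that $g_iC$ $\theta$-follows $V_i'$. Let $B$ be the closed $\rho$-neighbourhood of $C$, and $A$ the complement of its open $\rho$-neighbourhood. Then $A$ misses $C$, so $g_iB$ $\theta$-follows $V_i'$ by \eqref{eq:linked}. Let $\rho \to 0$ and take a Hausdorff limit of continua.

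In particular, $g_i$ sends $C_i$, and also every set that $\theta$-follows $V_j$ for some $j \neq i$, to a set that $\theta$-follows $V_i'$. Likewise $g_i^{-1}$ sends every set that $\theta$-follows $V_j'$ for some $j \neq i$ to a set that $\theta$-follows $V_i$.

After cancellations, a nontrivial reduced word in $g_1^{-1}g_2$ and $g_1^{-1}g_3$ has the form $g_{i_{2k}}^{-1}g_{i_{2k-1}}\cdots g_{i_2}^{-1}g_{i_1}$, where $k \geq 1$ and consecutive indices are distinct. It sends $C_{i_1}$ to a set that $\theta$-follows $V_{i_{2k}}$, so it is not the identity.
\end{proof}

The next lemma produces linked arcs without any control on derivatives. A \emph{rectangle} is a topological embedding $\varphi\colon[-1,1]\times[0,1]\to M$. Its \emph{caps} are the images of $[-1,1]\times\{0\}$ and $[-1,1]\times\{1\}$, and its \emph{$\delta$-core} is the image of $(-\delta,\delta)\times(0,1)$. A closed set \emph{runs through $\varphi$ over} $[a,b]$ if it contains a continuum in $\varphi([a,b]\times[0,1])$ that meets both $\varphi(\{a\}\times[0,1])$ and $\varphi(\{b\}\times[0,1])$.

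\begin{lem} \label{lem:rectangles}
Let $0<\delta<1/2$. Let $\varphi,\varphi'$ be rectangles whose $\delta$-cores meet, and such that the image of each is disjoint from the caps of the other. Then there are $I,I' \in \{[\delta,1/2],[-1/2,-\delta]\}$ with the following property: if $M = A\cup B$ with $A,B$ closed, then $A$ runs through $\varphi$ over $I$ or $B$ runs through $\varphi'$ over $I'$.
\end{lem}

\begin{proof}
Let $Q,Q'$ be the two images, let $x$ be a point of both cores, and let $s'\colon Q'\to[-1,1]$ be the first coordinate of $\varphi'$. Define a map $Q \to \R/2\Z$ to be $s'$ on $Q \cap Q'$ and $1$ elsewhere. It is continuous, because $Q$ meets $\partial Q'$ only where $s' = \pm1$. Let $h\colon Q\to\R$ be its lift with $h(x) = s'(x)$. The upper cap of $\varphi$ misses $Q'$, so $h$ is a constant odd integer on it. Choose $I'$ with the same sign as this integer.

The level curve of $s'$ through $x$ ends on the caps of $\varphi'$, which lie outside $Q$. So it contains a path $\alpha \subseteq Q$ from $x$ to $\partial Q$, and $h = h(x)$ along $\alpha$. Since $\alpha \subseteq Q'$, it cannot end on a cap of $\varphi$. Hence it ends on one of the two other sides, and it runs through $\varphi$ over the interval $I$ on that side.

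Suppose that $A$ does not run through $\varphi$ over $I$. By \eqref{P2}, $B$ contains a continuum in $\varphi(I\times[0,1])$ joining the two caps. This continuum meets $\alpha$ by \eqref{P3}. So $h$ takes on it both the odd value above and the value $h(x)\in(-\delta,\delta)$. By \eqref{P1}, $h$ maps a subcontinuum onto $I'$. This subcontinuum lies in $Q'$, and $s' = h$ on it. Thus $B$ runs through $\varphi'$ over $I'$.
\end{proof}

In the next two statements, $\nu$ is an ergodic stationary measure with exponents $0$ and $\lambda<0$ that is not $G$-invariant. For a $C^1$-open set $O$ of arcs, let $\mathcal E_O$ be the set of $p$ such that $W(p)$ contains an arc of $O$. An arc is \emph{$\nu$-essential} if $m_\nu(\mathcal E_O)>0$ for each of its neighbourhoods $O$. We call $p = (\omega,x)$ \emph{$\nu$-regular} if
\begin{itemize}
	\item its forward $F$-orbit equidistributes towards $m_\nu$,
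	\item every arc in $W(p)$ is $\nu$-essential, and
	\item for every neighbourhood $V$ of $x$ in $W(p)$, every $\nu$-essential arc is a $C^1$-limit of $G$-translates of arcs in $V$.
\end{itemize}
These conditions depend only on $x$ and on the future. Since $\nu$ is quasi-invariant and ergodic, either \eqref{it:b} holds or $\nu(W(p)) = 0$ for almost every $p$. In the second case we call $\nu$ \emph{diffuse}.

\begin{lem} \label{lem:typical}
Almost every $p = (\omega,x)$ has the following properties.
\begin{enumerate}
	\item \label{it:t1} It is $\nu$-regular.
	\item \label{it:t2} In $W(p)$, the point $x$ is accumulated from both sides by points $y$ such that $(\omega,y)$ is $\nu$-regular.
	\item \label{it:t3} If $\nu$ is diffuse, then every arc of $W(p)$ through $x$ is a $C^1$-limit, from either side, of arcs that are disjoint from $W(p)$ and lie in stable manifolds of $\nu$-regular points $(\omega,y)$.
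\end{enumerate}
\end{lem}

\begin{proof}
\eqref{it:t1} The first condition is the ergodic theorem. Let $O$ range over a countable base. Almost every $p$ avoids all the null sets $\mathcal E_O$, which gives the second condition.

Suppose that $m_\nu(\mathcal E_O)>0$. For some $C$ there is a set $\mathcal E \subseteq \mathcal E_O$ of positive measure on which an arc of $O$ and the base point lie in a common arc of the stable manifold whose $n$th image has length at most $Ce^{-n/C}$ for all $n$. For $m_\nu$-almost every $p$ we have $F^{-n}p \in \mathcal E$ for infinitely many $n$. So every neighbourhood of $x$ in $W(p)$ contains a $G$-translate of an arc of $O$. This gives the third condition.

\eqref{it:t2} For a measure without atoms on an interval, almost every point has positive mass arbitrarily close to it on both sides. Apply this to the conditional measures of Theorem \ref{teo:BRH}, and use \eqref{it:t1}.

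\eqref{it:t3} Fix a compact interval $I$ with rational endpoints and with $0$ in its interior. By Lusin's theorem we may restrict to a compact set $\mathcal L$ of regular points on which $\nu(W(p))=0$ and $p \mapsto \gamma_p|_I$ is defined and $C^1$-continuous. Fix $\omega$, and let $\mathcal L_\omega$ be the corresponding slice.

Near any point of $\mathcal L_\omega$, sliding along the curves $\gamma_{(\omega,y)}$ defines a continuous map $\pi$ from $\mathcal L_\omega$ to a short transversal. Its fibres lie in stable manifolds, so they are $\nu$-null. Hence, for each small set $U$ in a countable base of $M$, the image under $\pi$ of $\nu|_{\mathcal L_\omega\cap U}$ has no atoms. It follows that $\nu$-almost every $x \in \mathcal L_\omega$ is a limit of points $y \in \mathcal L_\omega\setminus W(\omega,x)$ with $\pi(y)$ on a prescribed side of $\pi(x)$. The arcs $\gamma_{(\omega,y)}|_I$ converge to $\gamma_{(\omega,x)}|_I$ and are disjoint from $W(\omega,x)$.
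\end{proof}

\begin{prop} \label{prop:triangle}
If $\nu$ is not laminated, then there is a triangle of $\nu$-essential arcs.
\end{prop}

\begin{proof}
By assumption $\nu$ is diffuse and \eqref{it:a} fails.

\begin{claim}
There are a point $x$ and sequences $\omega^1,\omega^2,\ldots$ such that each $(\omega^k,x)$ satisfies the conclusions of Lemma \ref{lem:typical} and the curves $W_k = W(\omega^k,x)$ pairwise branch.
\end{claim}

\begin{proof}[Proof of the claim]
For $p = (\omega,x)$, let $\mathcal G(p)$ be the set of $\omega'$ such that $W(\omega',x)$ and $W(p)$ have the same germ at $x$, and put $q(p) = \P[\mathcal G(p)]$. Then $q(F^np)$ is the conditional probability of $\mathcal G(p)$ given that $\omega'_t = \omega_t$ for $0 \leq t<n$. In particular $q(Fp)>0$ implies $q(p)>0$, so $\{q>0\}$ is null or conull by ergodicity.

For fixed $x$, only countably many germs have positive probability. L\'evy's zero-one law therefore gives $q(F^np)\to1$ almost everywhere on $\{q>0\}$. By Poincar\'e recurrence, $q=1$ almost everywhere on this set.

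If $q=0$ almost everywhere, take $x$ typical and the $\omega^k$ independent. The germs are then pairwise distinct.

Suppose that $q=1$ almost everywhere. Since \eqref{it:a} fails, there are a constant $C$ and a set $\mathcal E$ of positive measure such that, for $(\omega,x) \in \mathcal E$ and a positive measure set of $\omega'$, the curve $W(\omega',x)$ leaves $W(\omega,x)$ within an arc around $x$ whose images under $f^n_\omega$ have length at most $Ce^{-n/C}$.

For $m_\nu$-almost every $p = (\omega,x)$ we have $F^{-n}p \in \mathcal E$ for infinitely many $n$. Push the corresponding curves forward from time $-n$ to time $0$. The results are stable manifolds through $x$, for the futures $(\omega_{-1}^{-1},\ldots,\omega_{-n}^{-1},\omega_0',\omega_1',\ldots)$, and these futures form a set of positive measure. Such a curve has the same germ as $W(p)$, and leaves it within distance $Ce^{-n/C}$ of $x$. We thus obtain typical curves that leave $W(p)$ on the same side of $x$ at distinct positive distances. They pairwise branch.
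\end{proof}

If three of the $W_k$ have distinct tangents at $x$, they contain the required triangle. Otherwise, four of them have the same tangent. Fix an oriented transversal $T$ at $x$.

Two of these four curves, $W_k$ and $W_l$, agree from $x$ up to a point where they separate, which may be $x$ itself. Take an arc of $W_l$ that goes slightly past this point, and tubular coordinates around it in which $T$ is the fibre over $x$. There $W_k$ is the graph of a function that does not vanish identically. Choose a point where it is nonzero, and write $k>l$ or $l>k$ according to whether $W_k$ is above or below $W_l$ at that point.

Every tournament on four vertices contains a transitive triple, so we may assume that $1>2$, $2>3$ and $1>3$. By Lemma \ref{lem:typical}, there are essential arcs $Z_1$ and $Z_3$, arbitrarily close to the relevant parts of $W_1$ and $W_3$, that meet $T$ strictly below and strictly above $x$ respectively. Let $Z_2$ be the relevant part of $W_2$. For $k<l$ in $\{1,2,3\}$, the arc $Z_k$ is below $Z_l$ on $T$ and above it at the chosen point. So $(Z_1,Z_2,Z_3)$ is a triangle.
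\end{proof}

For the rest of this subsection, let $K \subseteq M$ be nonempty, closed and $G$-invariant. Assume that $K$ carries no invariant probability measure and that $G$ has no nonabelian free subgroup. Put $J(\omega,x) = \log\Jac\omega_0(x)$. For an ergodic measure $m$, the integral $\int J\,dm$ is the sum of the exponents.

\begin{lem} \label{lem:types}
For every ergodic $\P$-invariant measure $m$ on $\Omega\times K$, exactly one of $m$ and $\iota_*m$ is Markov. The Markov one has exponents $0$ and $\lambda<0$. In particular, $m$ is Markov if $\int J\,dm<0$, and $\int J\,dm>0$ otherwise.
\end{lem}

\begin{proof}
One exponent vanishes, by Theorem \ref{teo:hyp}. So $m$ or $\iota_*m$ is Markov, by Theorem \ref{teo:invariance}. They are not both Markov, since $K$ has no invariant measure. If the Markov one had no negative exponent, Theorem \ref{teo:invariance} would make the other one Markov too.
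\end{proof}

\begin{lem} \label{lem:ford}
For every $n \geq 1$, with probability at least $1/24$ there is $x \in K$ such that $\Jac f^n_\omega(x)\geq1$ and $\Jac f^{-n}_\omega(x)\geq1$.
\end{lem}

\begin{proof}
The elements $f^n_\omega$ and $f^{-n}_\omega$ are the products of two independent random words. Suppose that the lemma fails. Then there are words $v_1,\ldots,v_4$ such that, for each of the $24$ unordered pairs $\{v_i^{\pm1},v_j^{\pm1}\}$ with $i \neq j$, the two Jacobians are never both at least $1$ at a point of $K$.

Let $(w_k)$ be given by Lemma \ref{lem:four}. Take $x_1 \in K$ and put $x_{k+1} = [w_k]x_k$. The numbers $\Jac([w_{k-1}]\cdots[w_1])(x_1)$ are periodic in $k$. At an index $k>1$ where they are minimal, we have $\Jac[w_k](x_k)\geq1$ and $\Jac[w_{k-1}^{-1}](x_k)\geq1$. This contradicts the choice of the $v_i$.
\end{proof}

The next proposition is the heart of the proof. We have no control on the trajectory of Lemma \ref{lem:ford} between its contracting and expanding phases, and none is needed. It is enough to enclose it, at both ends, between stable manifolds that do not change phase.

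\begin{prop} \label{prop:link}
Assume that every ergodic stationary measure on $K$ is diffuse. Then there are ergodic stationary measures $\nu,\nu'$ on $K$ such that every $\nu$-essential arc is linked to every $\nu'$-essential arc.
\end{prop}

\begin{proof}
We consider parameters $\Pi = (Y,\theta,\delta,\epsilon,N,L)$, where $Y$ belongs to a fixed countable dense subset of $C([-1,1],M)$, the numbers $\theta,\delta,\epsilon$ are positive rationals, and $N,L$ are positive integers. A rectangle $\varphi$ is \emph{$\Pi$-adapted to $\omega$} if
\begin{enumerate}[label=(R\arabic*), ref=R\arabic*]
	\item \label{R1} $d(\varphi(s,t),Y(s))\leq\theta$ for all $(s,t)$,
	\item \label{R2} $\Jac f^N_\omega<1$ on the image of $\varphi$, and
	\item \label{R3} for every $n \geq L$, at most $\epsilon n$ integers $t \in [0,n]$ are exceptional. Here $t$ is \emph{exceptional} if $\Jac f^{-N}_{\sigma^t\omega}\leq1$ at some point of the image of the caps under $f^t_\omega$.
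\end{enumerate}
Let $\mathcal U_\Pi$ be the set of $(\omega,x)$ such that $x$ lies in the $\delta$-core of a rectangle that is $\Pi$-adapted to $\omega$. It is a countable union of products $\mathcal A\times U$, with $U$ in a countable base of $M$ and $\mathcal A\subseteq\Omega$ analytic. Let $\mathfrak A$ be the countable algebra generated by the cylinders and by these sets $\mathcal A$, for all $\Pi$.

By Lemma \ref{lem:ford}, we can fix $\omega$ such that the event in that lemma occurs for infinitely many $n$, at points $x_n \in K$. We may also require that the backward $\sigma$-orbits of $\omega$ and $\check\omega$ visit each set of $\mathfrak A$ with frequency equal to its probability. From now on $n$ ranges over a subsequence along which
\[
	\frac1n\sum_{i=-n}^{-1}\delta_{F^i(\omega,x_n)} \longrightarrow m \qquad\text{and}\qquad \frac1n\sum_{j=0}^{n-1}\delta_{\iota F^j(\omega,x_n)} \longrightarrow m'.
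\]
The measures $m$ and $m'$ are $\P$-invariant and live on $\Omega\times K$. Moreover,
\begin{equation} \label{eq:frequency}
\begin{aligned}
	\liminf_n \tfrac1n\,\#\{-n\leq i<0 \mid F^i(\omega,x_n)\in\mathcal U_\Pi\} &\geq m(\mathcal U_\Pi),\\
	\liminf_n \tfrac1n\,\#\{0\leq j<n \mid \iota F^j(\omega,x_n)\in\mathcal U_\Pi\} &\geq m'(\mathcal U_\Pi).
\end{aligned}
\end{equation}
Indeed, these inequalities hold for open sets. They extend to finite unions of products $\mathcal A\times U$ by approximating each $\mathcal A$ by a finite union of cylinders, since the symmetric differences are visited with the right frequency. They then extend to countable unions.

The choice of $x_n$ and the identity $J\circ\iota = -J\circ F^{-1}$ give $\int J\,dm\leq0$ and $\int J\,dm'\leq0$. By Lemma \ref{lem:types}, a positive proportion of the ergodic components of each of $m$ and $m'$ are Markov.

Choose $a>0$ such that the set $D$ of points $p$ with exponents $0$ and $\lambda<0$ for which $\gamma_p$ is defined on $[-2a,2a]$ has $m(D)>0$. For $p \in D$ and $s \in [-1,1]$, put $V_p(s) = \gamma_p(as)$. For $m$-almost every $p \in D$, the arc $V_p$ lies in the support of the law of these arcs in $C([-1,1],M)$. So we can choose an ergodic component $m_\nu$ of $m$ and a point $p_0 \in D$ satisfying Lemma \ref{lem:typical} for $\nu$, such that $V = V_{p_0}$ lies in this support. Define $D'$, $\nu'$ and $V'$ in the same way from $m'$.

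By Lemma \ref{lem:typical}\eqref{it:t2}, there is a rational $\delta\in(0,1/2)$ such that each of the four arcs $V(\pm[\delta,1/2])$ and $V'(\pm[\delta,1/2])$ is a neighbourhood of a regular point in its stable manifold.

Now fix a rational $\theta>0$. Take $Y$ and $Y'$ in the countable dense set, within $\theta/3$ of $V$ and $V'$. Let $D_\theta$ be the set of $p \in D$ such that $V_p$ is within $\theta/3$ of $V$, and define $D_\theta'$ likewise. Choose $c>0$ with $m(D_\theta)>2c$ and $m'(D'_\theta)>2c$, and a rational $\epsilon\in(0,c^2/4)$.

\begin{claim}
There are $N$ and $L$ such that $m(\mathcal U_\Pi)>c$ and $m'(\mathcal U_{\Pi'})>c$, where $\Pi = (Y,\theta,\delta,\epsilon,N,L)$ and $\Pi' = (Y',\theta,\delta,\epsilon,N,L)$.
\end{claim}

\begin{proof}[Proof of the claim]
The set $\mathcal U_\Pi$ increases with $L$. By Fatou's lemma, it is therefore enough to show that almost every $p \in D_\theta$ lies in $\bigcup_L\mathcal U_\Pi$ for all large $N$; the argument for $D'_\theta$ is the same. So let $p = (\xi,z) \in D_\theta$ satisfy Lemma \ref{lem:typical} for an ergodic component $m_\tau$ of $m$, with exponents $0$ and $\lambda<0$.

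The images $f^N_\xi V_p$ shrink, so $\frac1N\log\Jac f^N_\xi \to \lambda$ uniformly on $V_p$. Hence for all large $N$ we have $\Jac f^N_\xi<1$ on $V_p$. For all large $N$ the closed set
\[
	\mathcal B_N = \{(\zeta,y) \mid \log\Jac f^{-N}_\zeta(y)\leq1\}
\]
also satisfies $m_\tau(\mathcal B_N)<\epsilon/2$. Fix such an $N$.

By Lemma \ref{lem:typical}\eqref{it:t3}, there are arcs in stable manifolds of two regular points $(\xi,y^+)$ and $(\xi,y^-)$ that are graphs over $V_p$ in a tubular neighbourhood, one on each side and as close to $V_p$ as we wish. Let $\varphi$ parametrize the region between them. Its $\delta$-core contains $z$, and it satisfies \eqref{R1} and \eqref{R2} if it is thin enough.

The images of the two caps under $f^t_\xi$ converge uniformly to $f^t_\xi y^{\pm}$. So if $t$ is large and exceptional, one of the points $F^t(\xi,y^\pm)$ lies in $\mathcal B_N$. These points equidistribute towards $m_\tau$, so the exceptional times have upper density less than $\epsilon$. This gives \eqref{R3} for large $L$.
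\end{proof}

Take $n \geq L$ large. By \eqref{eq:frequency}, there are at least $cn$ times $i \in [-n,0)$ at which $f^i_\omega x_n$ lies in the $\delta$-core of a rectangle $\varphi_i$ that is $\Pi$-adapted to $\sigma^i\omega$. There are also at least $cn$ times $j \in [0,n)$ at which $f^j_\omega x_n$ lies in the $\delta$-core of a rectangle $\varphi_j'$ that is $\Pi'$-adapted to the reversal of $\sigma^j\omega$.

Each of these rectangles has at most $2\epsilon n$ exceptional times in $[0,2n]$. So there are at most $4\epsilon n^2<c^2n^2$ pairs $(i,j)$ for which $j-i$ is exceptional for $\varphi_i$ or for $\varphi'_j$. Choose one of the other pairs, and put $g = f^{j-i}_{\sigma^i\omega}$.

We have $\Jac f^{-N}_{\sigma^j\omega}>1$ on the image under $g$ of the caps of $\varphi_i$, whereas $\Jac f^{-N}_{\sigma^j\omega}<1$ on $\varphi_j'$ by \eqref{R2}. Symmetrically, $\Jac f^N_{\sigma^i\omega}>1$ on the image under $g^{-1}$ of the caps of $\varphi'_j$, whereas $\Jac f^N_{\sigma^i\omega}<1$ on $\varphi_i$. So each of the rectangles $\varphi_i$ and $g^{-1}\varphi'_j$ is disjoint from the caps of the other. Their cores both contain $f^i_\omega x_n$.

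By Lemma \ref{lem:rectangles} and \eqref{R1}, there are $I,I' \in \{[\delta,1/2],[-1/2,-\delta]\}$ such that $g$ satisfies \eqref{eq:linked} for the arcs $V(I)$ and $V'(I')$, with $2\theta$ in place of $\theta$. Let $\theta\to0$ along a sequence for which $I$ and $I'$ are constant. We conclude that $V(I)$ and $V'(I')$ are linked.

Both arcs are neighbourhoods of regular points. So every $\nu$-essential arc is a limit of $G$-translates of subarcs of $V(I)$, and similarly for $\nu'$ and $V'(I')$. Being linked is preserved by these operations, which proves the proposition.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{teo:main}}]
Suppose that \eqref{it:A1}, \eqref{it:A2} and \eqref{it:A3} all fail. By Lemma \ref{lem:types}, every ergodic stationary measure on $K$ has exponents $0$ and $\lambda<0$. None is laminated, so all are diffuse. Let $\nu$ and $\nu'$ be given by Proposition \ref{prop:link}. Proposition \ref{prop:triangle} gives a triangle of $\nu$-essential arcs and a triangle of $\nu'$-essential arcs, and every arc of the first is linked to every arc of the second. By Lemma \ref{lem:pingpong}, $G$ contains a nonabelian free group, a contradiction.
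\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:ghys}}]
If the conclusion fails, Theorem \ref{teo:main} gives a laminated measure $\nu$ on $K$. In case \eqref{it:a}, the tangent line to $W(\omega,x)$ at $x$ almost surely does not depend on $\omega$. It defines an invariant measurable line field.

In case \eqref{it:b}, the $G$-translates of one stable manifold of positive measure carry $\nu$, by ergodicity. The measure $\nu$ has no atoms, since those of maximal mass would form a finite invariant set. Two $C^1$ curves have only countably many transverse intersections. So the tangent lines to these translates define an invariant line field $\nu$-almost everywhere. Both cases contradict the hypothesis.
\end{proof}

\end{document}
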